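\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Sp}{Sp}
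\DeclareMathOperator{\init}{in}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Monodromy of curve singularities]{Monodromy and vanishing cycles for space curve and complete intersection singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the geometric monodromy group for two classes of non-planar curve singularities. For a complete intersection whose Milnor fiber has genus at least five, it is the framed mapping class group, with exactly three hyperelliptic series of exceptions. For a curve in $\C^3$ that is not a complete intersection, it is the whole mapping class group, unless the curve is the union of a plane curve and a transverse line. The main tool builds the Milnor fiber of the special member of a pencil from that of the general member by attaching handles along vanishing cycles.
\end{abstract}

\maketitle

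\section{Introduction}

Let $X$ be a reduced complex curve singularity that is either a complete intersection, of any embedding dimension, or a curve in $\C^3$. Then $X$ has a versal deformation with smooth base $\cB$. Away from the discriminant $\Disc\subset\cB$, the fiber is a compact connected surface with boundary, the \emph{Milnor fiber} $\Sigma_X$. We write $g(X)$ for its genus. The \emph{geometric monodromy group} $\Gamma_X$ is the image of the representation
\[
\pi_1(\cB\setminus\Disc)\to\Mod(\Sigma_X),
\]
where mapping classes fix the boundary pointwise.

For plane curves of genus at least five, $\Gamma_X$ was computed by Portilla Cuadrado and Salter \cite{PS}. This paper treats the non-planar case. If $X$ is a complete intersection, the Poincar\'e residue is a nowhere vanishing $1$-form on $\Sigma_X$. It defines a framing $\phi$, and $\Gamma_X$ lies in the stabilizer $\Mod(\Sigma_X)[\phi]$. Our first result says when this is the only constraint. It involves Giusti's series \cite{Gi} of simple singularities
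\[
S_\mu=\{x^2+y^2+z^{\mu-3}=yz=0\},\qquad \mu\ge5.
\]

\begin{maintheorem}\label{thm:ci}
Let $X$ be a complete intersection curve singularity with $g(X)\ge5$. Then
\[
\Gamma_X=\Mod(\Sigma_X)[\phi]
\]
if and only if $X$ is not of type $A_\mu$, $D_\mu$ or $S_\mu$.
\end{maintheorem}

For the remaining space curves, no hypothesis on the genus is needed. A \emph{wedge} is the union of a singular plane curve germ $C$ and a line transverse to its plane.

\begin{maintheorem}\label{thm:space}
Let $X\subset(\C^3,0)$ be a reduced curve that is not a complete intersection. If $X$ is not a wedge, then $g(X)\ge2$ and
\[
\Gamma_X=\Mod(\Sigma_X).
\]
If $X$ is the wedge on $C$, then $\Sigma_X$ is $\Sigma_C$ with a disk removed, and $\Gamma_X$ is the preimage of $\Gamma_C$ in $\Mod(\Sigma_X)$.
\end{maintheorem}

\begin{remark}[Earlier work]
For complete intersections, the action of $\Gamma_X$ on homology is described by Janssen's theory of vanishing lattices \cite{J}. The theorem of \cite{PS} has been extended to positive braid knots by Ferretti \cite{Fe}. It has global counterparts for linear systems on projective surfaces, due to Banerjee and Salter \cite{BS24,BS25}. Certain weighted homogeneous singularities can be studied through pointed curves or abelian differentials, following Pinkham \cite{P} and Chen--Yu \cite{CY}. The deformations and discriminants of wedges were analyzed by Mond and van Straten \cite{MvS}. To our knowledge, $\Gamma_X$ had not been determined for non-planar singularities outside such special families.
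\end{remark}

\para{Vanishing cycles} A simple closed curve on $\Sigma_X$ is a \emph{vanishing cycle} if it collapses along some path in $\cB\setminus\Disc$ that ends at a fiber whose only singularity is a node. The proofs of the two theorems identify these curves.

\begin{maincor}\label{cor:vc}
Let $c\subset\Sigma_X$ be a nonseparating simple closed curve. If $X$ is as in Theorem \ref{thm:ci} and not of type $A$, $D$ or $S$, then $c$ is a vanishing cycle if and only if its winding number with respect to $\phi$ is zero. If $X$ is as in Theorem \ref{thm:space} and not a wedge, then $c$ is always a vanishing cycle.
\end{maincor}

\para{Idea of proof} The argument of \cite{PS} reads off vanishing cycles from an A'Campo divide, a construction that is specific to the plane. We use the following statement instead. It holds in every embedding dimension.

\begin{maintheorem}\label{thm:handles}
Let $X$ be a reduced curve singularity with smooth versal base. Let $v:(Y,0)\to(\C,0)$ be a smoothing of $X$, and let $u:(Y,0)\to(\C,0)$ be nonconstant on each branch of $X$. Let $X'$ be the germ $\{v=su\}$ at $0$, where $s\neq0$ is a sufficiently small point of a general ray in $\C$. Then $\Sigma_X$ contains disjoint properly embedded arcs $r_1,\dots,r_m$ and vanishing cycles $c_1,\dots,c_m$ such that:
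\begin{enumerate}
\item cutting $\Sigma_X$ along all the $r_i$ gives $\Sigma_{X'}$, up to isotopy;
\item $c_i$ crosses $r_i$ once and is disjoint from $r_j$ for $j\ne i$;
\item $\Gamma_X$ is generated by the image of $\Gamma_{X'}$ and the Dehn twists $T_{c_1},\dots,T_{c_m}$.
\end{enumerate}
\end{maintheorem}

The $c_i$ arise when a line becomes tangent to the branch curve of $(u,v):Y\to\C^2$. Gabrielov \cite{Ga} used this branch curve to compute intersection matrices of hypersurface singularities. To control the $c_i$ up to isotopy, we express them through lifts of paths under a branched covering, a device used for tangent curves in \cite{BS24}.

Theorem \ref{thm:handles}, together with the generation results of Calderon--Salter \cite{CS} and Chen--Salter \cite{ChS}, shows that $X$ has maximal monodromy once $X'$ does. Iterating, we may make the initial terms of the equations of $X$ general. A complete intersection is reduced in this way to a plane curve or to one of three families of genus five. A determinantal curve is reduced to $(t^3,t^4,t^5)$ or to a matrix with general linear part. In the latter case, a degeneration to a reducible curve gives an induction on the size of the matrix.

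\para{A question} Gorenstein curves in $\C^4$ are also smoothable and unobstructed, so Theorem \ref{thm:handles} applies to them.

\begin{question}
Which Gorenstein curve singularities in $\C^4$ satisfy $\Gamma_X=\Mod(\Sigma_X)[\phi]$?
\end{question}

\para{Organization} Sections \ref{S:def} and \ref{S:mcg} collect what we need about deformations and mapping class groups. Section \ref{S:tangent} proves Theorem \ref{thm:handles} and the resulting reduction procedure. Section \ref{S:branch} treats plane curves with an added smooth branch, which account for the non-planar exceptions. Section \ref{S:base} contains the base cases. Theorems \ref{thm:ci} and \ref{thm:space} are proved in Sections \ref{S:ci} and \ref{S:space}.

\section{Deformations of curve singularities}\label{S:def}

We refer to \cite{BG,L} for generalities. If $X$ has $b$ branches, then $\Sigma_X$ has $b$ boundary components, and its first Betti number is
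\[
\mu=2g+b-1=2\delta-b+1.
\]
Any smooth versal base may be used to define $\Gamma_X$. Let $X'$ be a singular point of a fiber near $X$. By openness of versality, $\Sigma_{X'}$ is a subsurface of $\Sigma_X$, its vanishing cycles are vanishing cycles of $X$, and $\Gamma_{X'}$ maps into $\Gamma_X$. In particular, $g(X')\le g(X)$.

\subsection{Presentations} We write $X=M^{-1}(Z)$ for a map $M:(\C^N,0)\to(E,0)$ of one of two kinds.
\begin{enumerate}
\item[(a)] $X$ is a complete intersection, $E=\C^{N-1}$, and $Z=\{0\}$.
\item[(b)] $N=3$, $E$ is the space of $n\times(n+1)$ matrices with $n\ge2$, and $Z$ is the locus of rank less than $n$. We then call $X$ \emph{determinantal of size $n$}.
\end{enumerate}
By the Hilbert--Burch theorem, (b) covers exactly the space curves that are not complete intersections. In both cases, perturbing $M$ gives a flat deformation, and the polynomial perturbations of large bounded degree form a versal one \cite{Sc}. By Sard's theorem, $M+e$ defines a smooth curve for general small $e\in E$.

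Suppose that the coordinates of $\C^N$ have positive weights $w_j$, and those of $E$ have positive degrees $d_i$. We let $\cW$ be the set of $M$ whose $i$th entry has weighted order at least $d_i$ for all $i$. The \emph{initial part} $\init(M)$ consists of the terms of weight exactly $d_i$. Rescaling shows that $M$ is isomorphic to arbitrarily small perturbations of $\init(M)$. A reduced weighted homogeneous complete intersection curve has
\begin{equation}\label{eq:mu}
\mu=1+a\prod d_i\Big/\prod w_j,\qquad\text{where } a=\sum d_i-\sum w_j;
\end{equation}
see \cite{GH}.

For $X$ of size $2$, the linear parts of the two rows of $M$ are $3\times3$ matrices $P$ and $Q$. We call $\det(\lambda P+\nu Q)$ the \emph{cubic of $X$}.

\begin{lemma}\label{lem:size2}
Let $X$ have size $2$. If its cubic has a simple root, then $X$ is a wedge. Otherwise $X$ has a presentation in $\cW$ for the weights $(3,4,5)$ and the degrees $\left(\begin{smallmatrix}3&4&5\\4&5&6\end{smallmatrix}\right)$. No member of this $\cW$ has a cubic with a simple root.
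\end{lemma}

\begin{proof}
A simple root splits off a $1\times1$ block from the pencil. We may then assume that $M_{11},M_{22},M_{23}$ generate the maximal ideal $\fm$, and that $M_{21}\in\fm^2$. We look for $\alpha,\beta,\gamma\in\fm$ with
\[
M_{21}-\alpha M_{11}-\beta M_{22}-\gamma M_{23}+\alpha\beta M_{12}+\alpha\gamma M_{13}=0.
\]
Expand $M_{21},M_{12},M_{13}$ in the three generators and set the three coefficients equal to zero. The implicit function theorem solves this system. The corresponding row and column operations make $M_{21}=0$. Taking the new $M_{11},M_{22},M_{23}$ as coordinates gives
\[
M=\begin{pmatrix}w&A&B\\0&x&y\end{pmatrix}.
\]
Further column operations make $A$ and $B$ independent of $w$. Thus $X=\{wx=wy=yA-xB=0\}$ is a wedge.

If there is no simple root, a row operation makes the cubic a multiple of $\lambda^3$, possibly zero. We claim that an $m\times m$ pencil with determinant in $\C\lambda^m$ has bases in which $P$ is triangular and $Q$ is strictly triangular. Choose $0\ne e\in\ker Q$. By induction, it suffices to find a line $\ell\ni Pe$ such that the induced pencil $\C^m/\C e\to\C^m/\ell$ has determinant in $\C\lambda^{m-1}$. If $Pe\neq0$, take $\ell=\C Pe$. If $Pe=0$, this determinant depends linearly on a generator of $\ell$. It takes values in the $m$-dimensional space of binary forms of degree $m-1$, so some nonzero generator is sent into $\C\lambda^{m-1}$. This proves the claim.

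Every nonlinear monomial has weight at least $6$. Hence membership in $\cW$ is precisely this triangularity condition.
\end{proof}

\subsection{Transitivity}

\begin{lemma}\label{lem:trans}
Let $X$ be a complete intersection, or determinantal of size at least $3$, or of size $2$ with a cubic that has no simple root. Then $\Gamma_X$ acts transitively on the vanishing cycles.
\end{lemma}

\begin{proof}
It suffices to show that the fibers with exactly one node form a Zariski-open subset of an irreducible germ in $\cB$. For complete intersections, the discriminant is irreducible \cite[Chapter 4]{L}.

In the determinantal case, write $M_\theta$ for the matrix at $\theta\in\cB$. Consider the set $I$ of $(\theta,x,\xi,\eta)$, with $\xi\in\PP^{n-1}$ and $\eta\in\PP^n$, such that
\[
\xi M_\theta(x)=0,\qquad M_\theta(x)\eta=0,\qquad \xi\,\partial_iM_\theta(x)\,\eta=0\quad(i=1,2,3).
\]
For fixed $(x,\xi,\eta)$ these are affine conditions of constant rank on $\theta$, so $I$ is smooth. They force $x$ to be a singular point of the fiber, and they have a solution at every node. In particular, $I\to\cB$ is proper near $0$.

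The fiber of $I$ over $0$ is the intersection of three hyperplane sections of the Segre variety $\PP^{n-1}\times\PP^n$. For $n\ge3$ this is connected, since $2n-1>3$. For $n=2$ it maps onto the zero set of the cubic, with linear spaces as fibers. That zero set is a point or $\PP^1$, so the fiber is again connected. It therefore has arbitrarily small connected neighborhoods in the manifold $I$, and the image of $I$ is an irreducible germ.
\end{proof}

\section{Framings and generating sets}\label{S:mcg}

Suppose that $X$ is a complete intersection. A generator $\omega$ of the relative dualizing sheaf frames every smooth fiber, compatibly with the inclusions $\Sigma_{X'}\subset\Sigma_X$. Along the boundary, $\omega$ is nonvanishing over all of $\cB$. Hence $\Gamma_X$ preserves the isotopy class $\phi$ of this framing relative to the boundary. The winding number function, also written $\phi$, satisfies
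\begin{equation}\label{eq:twist}
\phi(T_c(c'))=\phi(c')+\langle c',c\rangle\phi(c).
\end{equation}
It follows that a nonseparating vanishing cycle has winding number zero.

The next definition lets us treat both classes of singularities at once.

\begin{definition}[Admissible, full]
Let $S\subset\Sigma_X$ be a connected subsurface.

If $X$ is a complete intersection, set $G(S)=\Mod(S)[\phi]$ and $g_0=5$. A simple closed curve in $S$ is then \emph{admissible} if it is nonseparating in $S$ and has winding number zero.

If $X$ is determinantal, set $G(S)=\Mod(S)$ and $g_0=2$. Every nonseparating simple closed curve in $S$ is then \emph{admissible}.

We say that $S$ is \emph{full} if $g(S)\ge g_0$ and all its admissible curves are vanishing cycles. We say that $X$ is full if $\Sigma_X$ is.
\end{definition}

When $g(S)\ge g_0$, the group $G(S)$ is generated by the twists about admissible curves, and it acts transitively on these curves. This is classical for $\Mod(S)$; in the framed case it is \cite[Propositions 2.15 and 5.11]{CS}. A full singularity therefore satisfies $\Gamma_X=G(\Sigma_X)$ and the conclusion of Corollary \ref{cor:vc}.

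\begin{lemma}[Stabilization]\label{lem:stab}
Let $S$ be full, and let $c$ be a vanishing cycle that meets $S$ in a single arc, nonseparating in $S$. Then a regular neighborhood $S^+$ of $S\cup c$ is full.
\end{lemma}

\begin{proof}
By transitivity, it suffices to know that $G(S)$ and $T_c$ generate $G(S^+)$. In the unframed case this is \cite[Lemma 4.2]{ChS}.

In the framed case we use \cite[Theorem B.II]{CS}. It states that $G(S^+)$ is generated by the twists about any sequence of admissible curves of the following kind. The first curves form a \emph{core}: they meet pairwise at most once, their intersection graph is a tree containing $E_6$, and their neighborhood has genus at least $5$. Each later curve meets the neighborhood of its predecessors in one arc. The neighborhood of all the curves is $S^+$.

A subsurface $S_0\subset S$ of genus $g(S)$ with connected boundary is the neighborhood of a core, by the framed change-of-coordinates principle \cite[Section 2]{CS}. The surface $S$ is obtained from $S_0$ by attaching disjoint handles. Close up each handle by an arc in $S_0$ that crosses a fixed curve of winding number $1$ exactly once. By \eqref{eq:twist}, twisting about that curve makes the result admissible. Finally, append $c$ to the sequence.
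\end{proof}

We also use two known monodromy computations.

\begin{theorem}[Portilla Cuadrado--Salter \cite{PS}]\label{thm:PS}
A plane curve singularity of genus at least $5$ is full unless it is of type $A_\mu$ or $D_\mu$. For those two types, the monodromy commutes with a hyperelliptic involution after capping the boundary, so it is a proper subgroup of the framed mapping class group.
\end{theorem}

\begin{theorem}[Calderon--Salter {\cite[Theorem A]{CS}}]\label{thm:CS}
Consider a non-hyperelliptic component of a stratum of holomorphic abelian differentials of genus at least $5$. Its monodromy group, in the mapping class group of the surface punctured at the zeros, is the stabilizer of the framing defined by the differential.
\end{theorem}

\section{Tangential degenerations}\label{S:tangent}

\subsection{The branch curve} Let $Y,u,v$ be as in Theorem \ref{thm:handles}. The surface $Y$ is Cohen--Macaulay and smooth away from $0$, hence normal. The map $(u,v):Y\to\C^2$ is finite. Let $\Delta$ be its reduced branch curve. Since $X$ is reduced, $\Delta$ does not contain the $u$-axis.

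Each branch of $\Delta$ other than the $v$-axis has a Puiseux expansion $v=cu^{\alpha}+\cdots$ with $c\ne0$. We call $\alpha=p/q$, in lowest terms, its \emph{exponent}. Multiply $v$ by a general constant of modulus one, so that none of the numbers $c^q$ is real and positive. We may then take $s>0$. Near the origin,
\begin{equation}\label{eq:quadrant}
\Delta\cap\{u>0,\ v\ge0\}=\emptyset.
\end{equation}

Fix a small disk $\DD$ in the $u$-plane. Let $X_\tau\subset Y$ be the preimage of the line
\[
v=s(u-\tau),\qquad u\in\DD.
\]
The function $u$ presents $X_\tau$ as a branched covering of $\DD$. We call the points of $\DD$ where the line meets $\Delta$ the \emph{roots}. The curve $X_\tau$ is smooth unless $\tau=0$ or the line is tangent to $\Delta$. In the latter case, we call $\tau\neq0$ a \emph{critical value}. A path that ends at a simple tangency determines a \emph{vanishing arc} in $\DD$, joining the two roots that collide.

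Our basepoint is a real $\tau>0$ that is very small compared with every relevant power of $s$. Let $D$ be a small disk about $0$ that contains exactly the roots that tend to $0$ with $\tau$. We call the other roots \emph{outer}. The part of $X_\tau$ over $D$ is $\Sigma_{X'}$.

\begin{proposition}\label{prop:arcs}
For small $s$, each critical value comes from a single simple tangency. There are paths from the basepoint to the critical values, whose union is a tree in $\C^*$ with the critical values as leaves, and there is a tree $\Lambda\subset\DD$ meeting $D$ in one point, such that:
\begin{enumerate}
\item the outer roots are the leaves of $\Lambda$ outside $D$;
\item each vanishing arc lies in $D\cup\Lambda$ and joins a root in $D$ to an outer root;
\item each outer root lies on exactly one vanishing arc.
\end{enumerate}
\end{proposition}

\begin{proof}
An outer root satisfies $v/u\approx s$, and a tangency satisfies $dv/du=s$. Both therefore lie on branches of exponent $\alpha>1$, with $|u|$ comparable to
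\[
\rho=s^{1/(\alpha-1)}.
\]
We treat one such exponent $\alpha=p/q$ at a time. Put $d=p-q$, and rescale by $u=\rho U$, $v=\rho^\alpha V$, $\tau=\rho T$. The line becomes $V=U-T$. As $s\to0$, a suitably normalized equation of $\Delta$ converges locally uniformly to a monomial times
\[
\prod_i(U^p-e_iV^q)^{k_i}.
\]
Here the $e_i$ are distinct and nonzero, and none is real and positive. We call this limit the \emph{model}.

\para{Step 1: Arcs in the model} Apart from $U=0$ and $U=T$, the model roots are the points $U=TW$ with
\[
R(W):=\frac{W^p}{(W-1)^q}=e_iT^{-d}
\]
for some $i$. Away from its zeros and poles, $R$ has a single critical point $W_0=p/d>1$. It is simple, and $\kappa=R(W_0)$ is positive. So the critical values of the model are the solutions $T_*$ of $\kappa T^d=e_i$. None of them is real and positive.

The set $\{|R|>\kappa\}$ consists of two disks $\Omega_1\ni1$ and $\Omega_\infty\ni\infty$. They contain the intervals $(1,W_0)$ and $(W_0,\infty)$, respectively. There is a conformal isomorphism $\psi:\{|z|>1\}\to\Omega_\infty$ with $R(\psi(z))=\kappa z^d$ that takes $(1,\infty)$ to $(W_0,\infty)$.

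Choose a general $T_1>0$ smaller than every $|T_*|$. Join $T_1$ to each $T_*$ by a straight segment in the coordinates $(\log|T|,\arg T)$, where $0\le\arg T<2\pi$. These segments meet each other, and the positive real axis, only at $T_1$. Prolong each one by the real interval $[T_0,T_1]$, where $T_0>0$ will be small. This gives a path $\beta$ from $T_0$ to $T_*$ along which $|T|$ strictly increases.

Let $T\in\beta$, and let $T'$ run over the part of $\beta$ from $T$ to $T_*$. Then $\kappa(T'/T)^d$ traces an embedded path that starts at $\kappa$ and has increasing modulus. It meets the set $\{e_jT^{-d}\}$ only at its endpoint. It has two lifts under $R$ starting at $W_0$, one in $\Omega_1$ and one in $\Omega_\infty$. Multiplying their union by $T$ gives an embedded arc $a_T$ that joins two model roots and avoids all the others. This arc varies continuously and shrinks to a point as $T\to T_*$. Hence $a_{T_0}$ is the vanishing arc of $\beta$ in the model.

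The arc $a_{T_0}$ has three parts. The \emph{middle} part comes from $T'\in[T_0,T_1]$ and is a segment of the real ray $U>T_0$. The \emph{inner} part lies in $T_0\Omega_1$. There $|R|\ge\kappa(T_1/T_0)^d$, so $|W-1|=O(T_0^{d/q})$. It follows that the inner part lies in the disk
\begin{equation}\label{eq:inner}
|V|<CT_0^\alpha,
\end{equation}
with $C$ independent of $T_0$. The \emph{outer} part is the image of the segment from $T_1$ to $T_*$ under the injective map $T'\mapsto T_0\psi(T'/T_0)$.

Thus the outer parts, over all $T_*$, form a tree that meets the ray $U\ge T_0$ only at their common initial point. As $T_0\to0$, the injective map converges to $T'\mapsto\kappa^{1/d}T'$. So the tree stays inside a fixed annulus $1/L<|U|<L$. For small $T_0$, its leaves are exactly the model roots in this annulus.

\para{Step 2: From the model to $\Delta$} For small $s$, a model root of multiplicity $k=k_i$ becomes a cluster of $k$ roots. Fix $T_*$, and put $U_*=T_*W_0$. On a small disk about $U_*$, the roots are the solutions of $k$ equations
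\[
\varphi_j(U)=T,\qquad j=1,\dots,k,
\]
where $V=U-\varphi_j(U)$ are the rescaled sheets of $\Delta$. All $\varphi_j$ converge to the same function, which has a nondegenerate critical point at $U_*$. A difference $\eta=\varphi_l-\varphi_j$ with $l\neq j$ is a rescaled nonzero Puiseux series, so it is asymptotic to its leading term. Therefore
\begin{equation}\label{eq:diff}
\eta\text{ has no zeros},\qquad \eta\to0,\qquad |\eta'|=O(|\eta|),
\end{equation}
uniformly as $s\to0$. If $U_j$ is the critical point of $\varphi_j$, the critical values of $\varphi_l$ and $\varphi_j$ differ by $\eta(U_j)+O(|\eta'(U_j)|^2)$. By \eqref{eq:diff} this is nonzero. So $T_*$ splits into $k$ distinct critical values, each with one simple tangency.

Now deform the functions by
\[
\varphi_j^\lambda(U)=\varphi_1(U)+(\varphi_j-\varphi_1)\bigl(U_*+\lambda(U-U_*)\bigr),\qquad 0\le\lambda\le1.
\]
The conditions \eqref{eq:diff} hold throughout. Hence roots with different indices never collide, and the critical values remain distinct. We may therefore compute the local vanishing arcs at $\lambda=0$ and carry them to $\lambda=1$ by an isotopy.

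At $\lambda=0$ the functions differ by constants. In a suitable coordinate $z$, the equations read $T-z^2=\gamma_j$, where the $\gamma_j$ are the critical values. Let $T_2$ be the point where $\beta$ enters a small fixed disk about $T_*$. Choose paths from $T_2$ that run together until they are very close to the $\gamma_j$, and then fan out disjointly. Their vanishing arcs are their preimages under $z\mapsto T_2-z^2$. Up to isotopy, these $k$ arcs agree with $a_{T_2}$ outside two small disks about its ends. Within each small disk, they fan out disjointly to the $k$ roots. This description persists at $\lambda=1$.

Along $\beta$ from $T_2$ back to $T_0$, no model roots collide. For small $s$, each cluster stays in a small disk that moves with its model root. Outside these disks, parallel transport for $\Delta$ may be taken to agree with that for the model. So the $k$ vanishing arcs at $T_0$ are obtained from $a_{T_0}$ by fanning out near its two ends. The outer parts of all the arcs of exponent $\alpha$ again form a tree $\Lambda_\alpha$. It lies in the annulus
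\[
A_\alpha=\{\rho/L<|u|<L\rho\}
\]
and meets the positive real axis in one point. Its leaves are the roots in $A_\alpha$, and each leaf lies on one arc.

\para{Step 3: Transport to the basepoint} Let $\tau$ decrease from $\rho T_0$ to the basepoint along the real axis. No critical value is met. By \eqref{eq:quadrant}, no root lies on the ray $u\ge\tau$. For small $T_0$ and $s$, no root lies on $\partial A_\alpha$.

Consider also the disk $K_\tau=\{|s(u-\tau)|\le C\tau^\alpha\}$, which at $\tau=\rho T_0$ is the disk in \eqref{eq:inner}. We may first enlarge $C$ and then choose $T_0$ with $CT_0^{\alpha-1}\le\frac12$. Then $\tau/2\le|u|\le3\tau/2$ on $K_\tau$. For such $u$, branches of exponent at least $\alpha$ have $|v|<C\tau^\alpha$, since $C$ is large. Branches of smaller exponent have $|v|>C\tau^\alpha$, since $s$, and hence $\tau$, is small. So no root lies on $\partial K_\tau$.

Parallel transport can therefore be chosen to respect $K_\tau$, the ray, and $A_\alpha$. At the basepoint, each arc of exponent $\alpha$ consists of an arc in $K_\tau\subset D$, a real segment, and a path in $\Lambda_\alpha$. The annuli for different exponents are disjoint. We take $\Lambda$ to be the union of the trees $\Lambda_\alpha$ and the real segment that joins them to $D$. Likewise, our paths in the $\tau$-plane run along the real axis and branch off in disjoint annuli, so their union is a tree.
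\end{proof}

\subsection{Proof of Theorem \ref{thm:handles}} The complement of $D\cup\Lambda$ in $\DD$ is an annulus. Join the outer roots to $\partial\DD$ by disjoint slits in this annulus. The preimage of the complement of the slits is $\Sigma_{X'}$ together with a collar.

Let $a$ be a vanishing arc. At the corresponding tangency, a point of $Y$ with ramification index $\ell\ge2$ gives an $A_{\ell-1}$ singularity, smoothed as $w^\ell=z^2-t$. The corresponding component of the preimage of $a$ is a graph with two vertices and $\ell$ edges $\epsilon_1,\dots,\epsilon_\ell$. The local Milnor fiber is a double cover of the $w$-plane, and the edges lie over the segments from $0$ to its $\ell$ branch points. Hence the curves $\epsilon_i\cup\epsilon_\ell$, for $i<\ell$, are vanishing cycles. Their twists generate the local monodromy group, because the corresponding half-twists generate the braid group.

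One vertex of this graph lies over an outer root. The $\ell$ lifts of the slit at that vertex alternate with the edges. For $i<\ell$, join the two lifts adjacent to $\epsilon_i$ and push the resulting arc slightly toward $\epsilon_i$. This gives $\ell-1$ disjoint arcs. The $i$th crosses $\epsilon_i$ once and meets no other lift of a vanishing arc. Cutting along them is the same, up to isotopy, as cutting along the $\ell$ lifts. Lifts of slits that end at unramified points do not affect the isotopy type. Collecting these curves and arcs over all $a$ proves (1) and (2).

For (3), enlarge $\cB$ by a trivial factor so that the family $\{v=su+t\}$ is a coordinate plane of $\cB$. The $t$-axis is not contained in $\Disc$. By Weierstrass preparation and the Zariski--van Kampen theorem, $\pi_1(\cB\setminus\Disc)$ is generated by loops in a general line parallel to this axis. Take that line close to the one parametrizing the curves $X_\tau$. Its points of intersection with $\Disc$ cluster near $\tau=0$ and near the critical values. Our paths form a tree, so $\Gamma_X$ is generated by the local monodromy groups of these fibers, transported along the paths. \qed

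\subsection{Propagating fullness} A curve $c_i$ might meet $\Sigma_{X'}$ in a separating arc, in which case Lemma \ref{lem:stab} does not apply to it. Part (3) of Theorem \ref{thm:handles} lets us find a suitable order for the handles.

\begin{proposition}\label{prop:pencil}
In Theorem \ref{thm:handles}, suppose that $X$ satisfies the hypothesis of Lemma \ref{lem:trans}. Suppose also that $X$ and $X'$ are both complete intersections or both determinantal. If $X'$ is full, then so is $X$.
\end{proposition}

\begin{proof}
For $I\subset\{1,\dots,m\}$, let $S_I$ be $\Sigma_X$ cut along the arcs $r_j$ with $j\notin I$. By assumption, $S_\emptyset$ is full. Choose a maximal $I$ such that $S_I$ is full.

For $j\notin I$, the curve $c_j$ meets $S_I$ in a single arc. By Lemma \ref{lem:stab} and maximality, this arc separates $S_I$. Hence $T_{c_j}$ acts trivially on the image $H$ of $H_1(S_I)$ in $H_1(\Sigma_X)$. The other generators in Theorem \ref{thm:handles}(3) are supported on $S_I$, so $H$ is $\Gamma_X$-invariant.

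Now $H$ contains the class of a vanishing cycle. By Lemma \ref{lem:trans}, it contains the classes of all of them. But for $j\notin I$, the arc $r_j$ pairs trivially with $H$ and nontrivially with $c_j$. So $I=\{1,\dots,m\}$.
\end{proof}

\begin{proposition}[Reduction to general initial part]\label{prop:generic}
Fix weights and degrees. In size $2$, assume that they are those of Lemma \ref{lem:size2}. Let $\cH$ be the vector space of initial parts. Suppose that there is a nonempty Zariski-open set $\cH^\circ\subset\cH$ such that every $M\in\cW$ with $\init(M)\in\cH^\circ$ defines a full singularity. Then every reduced curve with a presentation in $\cW$ is full.
\end{proposition}

\begin{proof}
Choose a basis $m_1B_1,m_2B_2,\dots$ of $\cH$, where $m_j$ is a monomial and $B_j$ is a coordinate vector of $E$. Let $\cH_j$ be the span of the first $j$ elements. We show by induction on $j$ that $X=M^{-1}(Z)$ is full whenever $\init(M)+\cH_j$ meets $\cH^\circ$. The case $j=0$ is the hypothesis.

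For the inductive step, let $k$ exceed all the degrees $d_i$. Consider
\[
Y=\{(x,v): M(x)+vB_j+v^kB'\in Z\}.
\]
As $B'\in E$ varies, the arcs $vB_j+v^kB'$ sweep out a set with nonempty interior. So $Y$ is a smoothing of $X$ for general $B'$. Let $u$ be $m_j$ plus general terms of order at least $k$. It is nonconstant on each branch of $X$.

The germ $X'$ has the presentation $M+suB_j+(su)^kB'\in\cW$, with initial part $\init(M)+sm_jB_j$. For all but finitely many $s$, the translate of $\cH_{j-1}$ through this point meets $\cH^\circ$. Thus $X'$ is full, and Proposition \ref{prop:pencil} applies.
\end{proof}

\section{Adding a smooth branch}\label{S:branch}

Let $C=\{F=0\}$ be a singular reduced plane curve. Write $F=yA-xB$ with $A,B\in\fm\subset\C\{x,y\}$. The wedge on $C$ is $C^\vee=\{wx=wy=F=0\}$. If $C$ has multiplicity at least $3$, we take $A,B\in\fm^2$ and also define the complete intersection
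\[
C^+=\{wx=A,\ wy=B\}.
\]
Up to isomorphism, $C^+$ depends only on $C$. Indeed, another choice of $(A,B)$ translates $w$, multiplying $F$ by a unit rescales $w$, and a change of the coordinates $(x,y)$ acts on the two equations by an invertible matrix. Taking $A=x^2+y^{\mu-3}$ and $B=0$ shows that $D_{\mu-1}^+=S_\mu$. For the deformations of wedges used below, compare \cite{MvS}.

\begin{lemma}\label{lem:branch}
Let $X=C^\vee$ or $X=C^+$. Then $\Sigma_X$ is $\Sigma_C$ minus a disk about a point $p$. The image of $\Gamma_X$ in $\Mod(\Sigma_C,p)$ is the whole preimage of $\Gamma_C$. A simple closed curve on $\Sigma_X$ is a vanishing cycle if its image in $\Sigma_C$ is one. Moreover:
\begin{enumerate}
\item if $X=C^\vee$, then $\Gamma_X$ contains the twist about the new boundary component;
\item if $X=C^+$, then the framing of $\Sigma_X$ is the restriction of that of $\Sigma_C$.
\end{enumerate}
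\end{lemma}

\begin{proof}
Let $A',B'$ range over small perturbations of $A,B$ in $\C\{x,y\}$, and put $F'=yA'-xB'$. Consider the family
\begin{equation}\label{eq:family}
wx=\varepsilon A',\qquad wy=\varepsilon B',\qquad F'=0.
\end{equation}
For $C^+$ we set $\varepsilon=1$. For $C^\vee$ we let $\varepsilon$ be a small parameter, so that the equations are the minors of $\left(\begin{smallmatrix}w&A'&B'\\ \varepsilon&x&y\end{smallmatrix}\right)$.

This family is versal. For $C^+$, the $x$- and $y$-derivatives of the equations eliminate $w$ from any first-order perturbation. For $C^\vee$, coordinate changes absorb perturbations of the entries $w,x,y$. Row and column operations then make the lower left entry constant and the other two entries independent of $w$.

A fiber of \eqref{eq:family} is smooth exactly when $\varepsilon\ne0$ and $\{F'=0\}$ is smooth. On that plane curve, $w=\varepsilon A'/x=\varepsilon B'/y$ has a single simple pole, at the origin $p$, and is small near the boundary. The region where $|w|$ exceeds a fixed small constant therefore maps properly and with degree one to a disk. So it is a disk about $p$, and its complement is $\Sigma_X$.

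Conversely, take a loop of smoothings of $C$, each with a marked point near the origin. Translating the marked point to the origin gives a loop in the family \eqref{eq:family}. This proves the statement about $\Mod(\Sigma_C,p)$. A nodal degeneration of $\{F'=0\}$ away from $p$ is also one of $X$. Curves on $\Sigma_X$ that are isotopic in $\Sigma_C$ differ by pushing $p$, so the statement about vanishing cycles follows.

A loop of $\varepsilon$ around $0$ rotates the new boundary once, which gives (1). For (2), eliminating $w$ identifies the Poincar\'e residue of $(wx-A',wy-B')$ with that of $F'$, up to sign.
\end{proof}

\section{Base cases}\label{S:base}

\subsection{Complete intersections} We say that a complete intersection has \emph{type I, II} or \emph{III} if it has a presentation in $\cW$ for the following data.
\[
\begin{array}{|c|c|c|}\hline
\text{type}&\text{weights}&\text{degrees}\\ \hline
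\text{I}&(1,\dots,1),\ N\ge4&(2,2,2,1,\dots,1)\\
\text{II}&(4,3,2)&(6,8)\\
\text{III}&(7,6,4)&(12,14)\\ \hline
\end{array}
\]
The next proof uses the correspondence between weighted homogeneous singularities and pointed curves or differentials, as in \cite{P,CY}.

\begin{proposition}\label{prop:baseci}
Every reduced curve of type I, II or III is full.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:generic}, we may assume that the initial part $f^0$ is general. It then defines a reduced curve $X_0$. In type I, eliminating variables reduces us to $N=4$.

Let $\cP$ be the space of tuples of polynomials $f=(f_i)$ of weighted degrees at most $d_i$. Let $\mathbf G$ be the connected group of changes of coordinates and of equations that preserve these degree bounds. Counting monomials and using \eqref{eq:mu} gives:
\[
\begin{array}{|c|cccc|c|}\hline
\text{type}&\dim\cP&\dim\mathbf G&\mu&a&\text{monomials of weight}<a\\ \hline
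\text{I}&45&20+9&17&2&1,x_1,x_2,x_3,x_4\\
\text{II}&9+15&10+4&11&5&1,z,y,x,z^2\\
\text{III}&9+12&9+3&10&9&1,z,y,x,z^2\\ \hline
\end{array}
\]
In each case,
\begin{equation}\label{eq:count}
\dim\cP-\dim\mathbf G+1=\mu.
\end{equation}

The stabilizer of $f^0$ contains $\C^*$. So by \eqref{eq:count}, the part of $T^1_{X_0}$ of nonpositive weight has dimension at least $\mu$. Greuel's theorem \cite{Gr} gives $\dim T^1_{X_0}=\mu$, so there is no part of positive weight. It follows that $\cP$ is versal at $f^0$, and that every germ with initial part $f^0$ is isomorphic to $X_0$. It remains to show that $X_0$ is full.

Let $\cP^\circ\subset\cP$ consist of the $f$ with general top-degree part for which the affine curve $C_f$ is smooth. Then $C_f$ is the Milnor fiber of its top-degree part with infinite collars attached. Its punctures $p_i$ correspond to the branches of that top-degree part. Let $\gamma_i$ be the order of the stabilizer in $\C^*$ of a general point of the $i$th branch. A polynomial of weighted degree $e$ has a pole of order at most $e/\gamma_i$ at $p_i$. The Poincar\'e residue $\omega_f$ vanishes there to order $a/\gamma_i-1$.

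Hence $m\omega_f$ is holomorphic on the completion $\bar C_f$ for each of the five monomials $m$ in the table. These include $1$ and all the coordinates. Therefore $\bar C_f$ is non-hyperelliptic of genus at least $5$, and the zeros of $\omega_f$ are exactly the punctures. We obtain a map from $\cP^\circ$ to a non-hyperelliptic component $\mathcal S$ of a stratum, with $\dim\mathcal S=2g+b-1=\mu$.

We claim that this map is dominant with connected fibers. The top-degree part of $f$ is reduced. So the weighted degree of a regular function on $C_f$ is the maximum over $i$ of $\gamma_i$ times its pole order at $p_i$. Thus the filtered coordinate ring of $C_f$ is determined by $(\bar C_f,\omega_f)$. Any two presentations of this ring in $\cP$ differ by an element of $\mathbf G$. That group rescales $\omega_f$ by a character $\chi$, so the nonempty fibers are orbits of $\ker\chi$. Rescaling one equation splits $\chi$, so $\ker\chi$ is connected. The claim now follows from \eqref{eq:count}.

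Consequently $\pi_1(\cP^\circ)$ surjects onto $\pi_1^{\mathrm{orb}}(\mathcal S)$. By Theorem \ref{thm:CS}, the monodromy group $\Pi$ of $\cP^\circ$ acts transitively on admissible curves.

Over a Zariski-open set of top-degree parts, the projection of $\cP^\circ$ is a locally trivial fibration. So the monodromy group of the fiber over $f^0$ is normal in $\Pi$. This subgroup is the image of $\Gamma_{X_0}$. One inclusion follows from local triviality, and the other from using $\C^*$ to shrink loops toward $f^0$.

The vanishing cycles of a complete intersection span its first homology \cite[Chapter 7]{L}, so one of them is admissible. By normality, the image of $\Gamma_{X_0}$ contains all admissible twists. Therefore $\Gamma_{X_0}$ is transitive on admissible curves, and all of them are vanishing cycles.
\end{proof}

\subsection{Determinantal curves of size two}

\begin{proposition}\label{prop:base2}
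A determinantal curve of size $2$ whose cubic has no simple root is full.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:size2} and Proposition \ref{prop:generic}, we may assume that the initial part is general. After rescaling, it is
\[
\begin{pmatrix}x&y&z\\y&z&x^2\end{pmatrix}.
\]
Then $X$ is a branch with semigroup $\langle3,4,5\rangle$. Its local ring is $\C+t^3\C\{t\}$, so $X$ is the monomial curve and $g(X)=2$.

By Pinkham's theorem \cite[Theorem 13.9]{P}, its smooth deformations of negative weight, modulo $\C^*$, form the moduli space of genus two curves with a marked non-Weierstrass point. The fibers are the complements of the marked point. This space is Zariski open in $\mathcal M_{2,1}$. Hence $\Gamma_X$ surjects onto the mapping class group of the once-punctured surface, and it is transitive on nonseparating curves. Adding a small constant to the upper left entry leaves an ordinary cusp at the origin, so some vanishing cycle is nonseparating.
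\end{proof}

\section{Proof of Theorem \ref{thm:ci}}\label{S:ci}

Types $A$ and $D$ are exceptions by Theorem \ref{thm:PS}. Suppose that the monodromy of $S_\mu=D_{\mu-1}^+$ contained all admissible twists. By Lemma \ref{lem:branch}, the same would hold for $D_{\mu-1}$. So type $S$ is also an exception.

Now let $g(X)\ge5$, with $X$ not of type $A$, $D$ or $S$. We show that $X$ is full. If $X$ is planar, this is Theorem \ref{thm:PS}. If its embedding dimension is at least $4$, it has type I. So let
\[
X=\{f_1=f_2=0\}\subset\C^3,\qquad f_1,f_2\in\fm^2,
\]
and let $q_1,q_2$ be the quadratic parts. As in the classifications of Giusti and Wall \cite{Gi,W}, we sort by the pencil of conics.

The following reduced weighted homogeneous curves have genus at most $4$, by \eqref{eq:mu}.
\[
\begin{array}{|l|c|c|}\hline
\text{equations}&\text{weights of }(x,y,z)&\\ \hline
\text{a conic and a cubic meeting transversely}&(1,1,1)&\mu=13,\ b=6\\
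(xy,\ x^2+c(y,z)),\ c\text{ a reduced cubic},\ y\nmid c&(3,2,2)&\mu=11,\ b=4\\
(y^2+z^3,\ x^2+z^3)&(3,3,2)&\mu=9\\
(y^2+xz,\ x^2+yz^2)&(5,4,3)&\mu=9\\
(y^2+xz,\ x^2+z^3)&(6,5,4)&\mu=8\\ \hline
\end{array}
\]
By semicontinuity of the genus, none of them is an initial part of $X$.

\para{Case 1: The quadratic parts are dependent} We may assume that $q_2=0$. Let $c$ be the cubic part of $f_2$. By the first row of the table, the scheme $\{q_1=c=0\}\subset\PP^2$ has a nonzero tangent vector. Place it at $[0:0:1]$, along the line $x=0$. Then $y^2$ divides both $q_1(0,y,z)$ and $c(0,y,z)$, so $X$ has type II.

\para{Case 2: The conics meet transversely at some point} That point gives a smooth branch of $X$. Choose coordinates $(x,y,w)$ in which this branch is the $w$-axis. Then
\[
(f_1,f_2)^T=K\,(x,y)^T,
\]
where the $2\times2$ matrix $K$ restricts on the $w$-axis to $w$ times an invertible matrix.

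By Weierstrass preparation, the quotient of $\mathcal O^2$ by the rows of $K$ is generated over $\C\{x,y\}$ by the standard basis. Hence $wI-K_0(x,y)=UK$ for some matrices $K_0$ and $U$. Restricting to the $w$-axis shows that $K_0(0)=0$ and that $U$ is invertible. Thus $X=C^+$ for a plane curve $C$ of multiplicity at least $3$. This curve is reduced, since $C\setminus\{0\}$ is isomorphic to the complement of the $w$-axis in $X$.

The curve $C$ is not of type $D$, because $X$ is not of type $S$. Also $g(C)=g(X)$. By Theorem \ref{thm:PS} and Lemma \ref{lem:branch}, $X$ is full.

\medskip
By the classification of pencils of conics, the remaining possibilities for $(q_1,q_2)$ are
\[
(y^2+xz,\,x^2),\qquad(y^2,\,x^2),\qquad(xy,\,x^2),\qquad(yz,\,x^2).
\]
Let $c(y,z)$ be the cubic part of $f_2(0,y,z)$.

\para{Case 3: $(y^2+xz,x^2)$} By the last row of the table, $c$ has no $z^3$ term. By the fourth row, it has no $yz^2$ term. So $X$ has type II.

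\para{Case 4: $(y^2,x^2)$} By the third row, one of the two equations has no $z^3$ term. By symmetry we may assume that it is $f_2$. Then $X$ has type III.

\para{Case 5: $(xy,x^2)$} By the second row, either $y\mid c$ or $c$ has a repeated factor. In the first case, $X$ has type III. In the second, make a linear change of $(y,z)$ so that $y^2\mid c$. Since $x$ still divides $q_1$, the curve has type II.

\medskip
In Cases 1, 3, 4 and 5, Proposition \ref{prop:baseci} shows that $X$ is full.

\para{Case 6: $(yz,x^2)$} For small $x$ and $\lambda$, the function $(y,z)\mapsto f_1+\lambda f_2$ has a nondegenerate critical point, with critical value $x^2(\lambda+O(x))$. Choose $\lambda=\lambda(x)$ so that this value is zero. By the Morse lemma with a parameter, we may then assume that $f_1=yz$. Apply Weierstrass preparation to $f_2$, complete the square in $x$, and reduce modulo $yz$. This gives
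\[
X=\{yz=x^2+y^k+z^l=0\},\qquad k,l\ge3.
\]
It is the union of curves of types $A_{k-1}$ and $A_{l-1}$, meeting in a scheme of length $2$. So $\mu=k+l+1$ and $b=\gcd(k,2)+\gcd(l,2)$. Since $g(X)\ge5$, we have $k+l\ge10$, and hence $1/k+1/l<1/2$.

Take $Y=\{x^2+y^k+z^l=0\}$, $v=yz$ and $u=x$ in Theorem \ref{thm:handles}. Then $X'$ is the plane curve $y^2z^2+s^2(y^k+z^l)=0$. Its Newton polygon shows that it has the same $\mu$ and $b$ as $X$, hence the same genus. Its $3$-jet is zero or a cube, so it is not of type $A$ or $D$. By Theorem \ref{thm:PS} and Proposition \ref{prop:pencil}, $X$ is full. \qed

\section{Proof of Theorem \ref{thm:space}, inductive step}\label{S:space}

The assertion about wedges is contained in Lemma \ref{lem:branch}. The other curves of size $2$ are covered by Lemma \ref{lem:size2} and Proposition \ref{prop:base2}. It remains to prove, by induction on $n\ge3$, that every determinantal curve of size $n$ is full. By Proposition \ref{prop:generic}, with all weights and degrees equal to $1$, we may assume that the linear part of $M$ is general.

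\para{Proof outline} We decompose $\Sigma_X$ into a Milnor fiber of size $n-1$ and a punctured plane curve $D$. We then fill $D$ with lifts of paths under a pencil $D\to\PP^1$. This follows the method by which \cite{BS24} fills one component of a reducible curve.

\para{Step 1: A reducible curve} Write $M=[A\,|\,f]$, where $A$ is square. The linear part of $A$ is general, so its determinant defines a smooth plane curve $D$ of degree $n$. Its cokernel is a line bundle $\cL$ on $D$ of degree $d=n(n-1)/2$. This bundle is generated by $H^0(\cL)=\C^n$, and $H^0(\cL(-1))=0$; see \cite{Be}.

Choose a general pencil $h_\sigma\in\C^n$ of sections. It defines a map $\pi:D\to\PP^1$ of degree $d$. When $n=3$, this is a general projection of a plane cubic, so it is simply branched. The linear part of $f$ is a general section of the very ample bundle $\cL(1)$. We may therefore assume that its zeros $q_j$ are simple, and that the points $\pi(q_j)$ are distinct regular values.

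The blowup of $\{\det A=0\}$ at the origin is a smooth surface with exceptional curve $D$. Dividing $A$ by a local equation of $D$ and taking the cokernel extends $\cL$ to this surface. The zero divisor of the section $f$ consists of $D$ and a transverse disk through each $q_j$.

Fix a small $\varepsilon\ne0$, and let $C_\sigma$ be the zero divisor of $f+\varepsilon h_\sigma$. Its image in $\C^3$ is the deformation of $X$ given by $[A\,|\,f+\varepsilon h_\sigma]$. This matrix has rank one at the origin, so the singularity there is determinantal of size $n-1$. Let $S_\sigma$ be its Milnor fiber.

Suppose that $\sigma$ stays away from the points $\pi(q_j)$. Then $C_\sigma$ smooths the nodes at all the $q_j$. It is identified, continuously in $\sigma$, with the complement $D^\circ$ in $D$ of small disks about the $q_j$. The points of $C_\sigma$ that map to the origin are those of $\pi^{-1}(\sigma)$. Hence
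\begin{equation}\label{eq:decomp}
\Sigma_X=S_\sigma\cup\bigl(D^\circ\setminus\{\text{small disks about }\pi^{-1}(\sigma)\}\bigr).
\end{equation}

If $n\ge4$, each $S_\sigma$ is full by induction. Suppose that $n=3$. For a regular value $\sigma$, the singularity at the origin has three smooth branches. Their tangents are independent, because $\cL\not\cong\mathcal O_D(1)$. So $S_\sigma$ is a pair of pants.

For $n=3$ and a critical value $\sigma$, \eqref{eq:decomp} then shows that $S_\sigma$ has genus one and two boundary components. By Proposition \ref{prop:base2} and Lemma \ref{lem:size2}, the singularity is a wedge. The plane curve has $\mu=2$, so it is an ordinary cusp. Every nonseparating curve on the Milnor fiber of a cusp is a vanishing cycle. By Lemma \ref{lem:branch}, the same holds on $S_\sigma$.

Thus for all $n\ge3$ and every critical value $\sigma$, all nonseparating curves of $S_\sigma$ are vanishing cycles.

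\para{Step 2: Handles from critical values} Fix a general $\sigma_0$. Write $S=S_{\sigma_0}$, with boundary curves $\beta_1,\dots,\beta_d$. Choose paths from $\sigma_0$ to the critical values of $\pi$ and to the points $\pi(q_j)$, disjoint except at $\sigma_0$. Along each path, \eqref{eq:decomp} is trivialized by lifting through $\pi$ an isotopy that pushes $\sigma$ along the path.

Consider the path to a critical value $\sigma$. At a ramification point of index $\ell$, its lifts form a star whose $\ell$ legs end on distinct curves $\beta_i$. Transported back to $\sigma_0$, the surface $S_\sigma$ is the union of $S$ with neighborhoods of these stars. Up to isotopy, each star amounts to $\ell-1$ disjoint handles, each joining two distinct $\beta_i$. We call them \emph{handles of the first kind}.

Close up the core of such a handle by any arc in $S$. The resulting curve crosses some $\beta_i$ once, so it is nonseparating in $S_\sigma$. By Step 1, it is a vanishing cycle. Since $D$ is connected, the handles of the first kind connect all the $\beta_i$ to one another.

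\para{Step 3: Handles from the points $q_j$} Near $q_j$, choose coordinates $(e,z)$ and a trivialization in which $D=\{e=0\}$ and $f=ez$. Then $C_\sigma$ is given by
\[
ez+\varepsilon h_\sigma(e,z)=0.
\]
At $q_j$ and $\sigma=\pi(q_j)$, the function $h_\sigma$ vanishes, while $\partial_zh_\sigma$ and $\partial_\sigma h_\sigma$ do not. The left side therefore has a nondegenerate critical point with $e=-\varepsilon\,\partial_zh_\sigma\ne0$. Its critical value vanishes for one $\sigma$ near $\pi(q_j)$. For this $\sigma$, the curve $C_\sigma$ has a node away from $D$.

The branch of the node close to $\{z=0\}$ contains the nearby point of $C_\sigma\cap D$, and it runs out to the boundary component at $q_j$. The vanishing cycle is thus a small circle in $D$ enclosing both $q_j$ and the nearby point of $\pi^{-1}(\sigma)$.

Transport this cycle back to $\sigma_0$. It becomes the band sum of some $\beta_i$ with the boundary curve at $q_j$, along the lift of the path that ends at $q_j$. It meets $S$ in one arc, which runs almost all the way around $\beta_i$. The rest of it is the core of a \emph{handle of the second kind}. All our handles can be taken disjoint, because the paths are.

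\para{Step 4: Filling the Milnor fiber} We first need a full subsurface containing $S$. If $n\ge4$, take $S$ itself.

If $n=3$, we may label the boundary so that two handles of the first kind join $\beta_1$ to $\beta_2$ and $\beta_2$ to $\beta_3$. Close them up by disjoint arcs in the pair of pants $S$, obtaining curves $c$ and $c'$. The five curves $\beta_1,c,\beta_2,c',\beta_3$ are vanishing cycles by Step 1. They form a chain on the union of $S$ and the two handles, which has genus two and one boundary component. The twists about such a chain generate its mapping class group, by Humphries' theorem; see \cite[Proposition 2.10]{LP}. So this union is full.

Now attach the remaining handles of the first kind, one at a time. Each corresponding vanishing cycle meets the current surface in one arc. That arc crosses a parallel copy of some $\beta_i$ once, so it is nonseparating.

Next attach the handles of the second kind. Each corresponding vanishing cycle again meets the current surface in one arc. That arc crosses once a closed curve running through a handle of the first kind at $\beta_i$, so it too is nonseparating. By Lemma \ref{lem:stab}, the final surface is full.

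The complement of our paths in $\PP^1$ is a disk with no critical values, and its preimage is a union of $d$ disks. So the complement of the final surface in $\Sigma_X$ consists of disks and boundary collars. Every nonseparating curve of $\Sigma_X$ can therefore be isotoped to a nonseparating curve of the final surface. Hence $X$ is full. \qed

\end{document}
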